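\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ff}{\mathfrak f}
\newcommand{\ve}{\varepsilon}
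\newcommand{\leg}[2]{\Bigl(\frac{#1}{#2}\Bigr)}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[Integral Hasse failures on quadric surfaces]{The frequency of integral Hasse failures\\ on quadric surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give asymptotic formulas for the number of indefinite quadratic equations in three variables, with coefficients at most $X$, that are soluble in every $\Z_p$ but not in $\Z$. For the diagonal equations $a_1x_1^2+a_2x_2^2+a_3x_3^2=n$ with $n$ fixed, this number is asymptotic to a positive multiple of $X^{3/2}(\log X)^{3/4}$, which closes the gap between the upper and lower bounds of Mitankin and Santens. For the representation of $n$ by a general ternary form the order of growth is $X^{9/2}$, and for the family of all quadratic equations in three variables it is $X^8/\sqrt{\log X}$. In the last two cases the leading constant is a sum of Euler products indexed by the real quadratic fields, and we determine the limiting distribution of the failures in the space of real coefficients.
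\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section{Introduction}

\subsection{Main results}

Let $V$ denote the affine space of polynomials
\[f(x)=Q(x)+b^tx+c,\qquad Q(x)=\tfrac12x^tAx,\]
of degree at most two in $x=(x_1,x_2,x_3)$, with the ten coefficients as coordinates. We write $\|f\|$ for the largest absolute value of a coefficient, and put
\[d=\tfrac12\det A,\qquad \Delta=\det\begin{pmatrix}A&b\\ b^t&2c\end{pmatrix}=4dc-b^t\adj(A)b.\]
We call $f\in V(\Z)$ a \emph{Hasse failure} if $d\Delta\neq0$, the form $Q$ is indefinite, and $f$ has a zero in $\Z_p^3$ for every prime $p$ but no zero in $\Z^3$. An example, due to Borovoi and Rudnick \cite{BR}, is $-9x_1^2+2x_1x_2+7x_2^2+2x_3^2-1$.

Fix an integer $n\ne0$. Let $N_n(X)$ be the number of Hasse failures of the shape $a_1x_1^2+a_2x_2^2+a_3x_3^2-n$ with $|a_i|\le X$. The problem of estimating $N_n(X)$ was taken up by Mitankin \cite{Mit}. His bounds were improved by Santens \cite{San} to
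\begin{equation}\label{santens}
X^{3/2}(\log X)^{1/2}\ll_n N_n(X)\ll_n X^{3/2}(\log X)^{3/2}.
\end{equation}
(A lower bound for $n=1$ gives one for every $n$, by scaling the equation.) Our first result shows that neither side is the true order.

\begin{maintheorem}\label{thmA}
For every $n\neq0$ there is a constant $c_n>0$, given in \eqref{cn}, such that
\[N_n(X)\sim c_n\,X^{3/2}(\log X)^{3/4}\qquad\text{as }X\to\infty.\]
\end{maintheorem}

The next two results remove the restriction to diagonal forms. In both, $\Omega$ is a bounded Jordan measurable subset of the relevant real coefficient space.

\begin{maintheorem}\label{thmB}
For every $n\ne0$ there is a constant $\fS_n>0$, given in \eqref{Sn}, such that the number of integral ternary forms $Q\in X\Omega$ for which $Q-n$ is a Hasse failure is
\[\Bigl(\frac{\fS_n}{2}\int_{\Omega_n}\frac{dQ}{\sqrt{|d(Q)|}}+o(1)\Bigr)X^{9/2}.\]
Here $\Omega_n$ is the set of indefinite $Q\in\Omega$ with $n\,d(Q)<0$.
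\end{maintheorem}

\begin{maintheorem}\label{thmC}
There is a constant $\fS>0$, given in \eqref{S}, such that the number of Hasse failures $f\in X\Omega$ is
\[\Bigl(\frac{\fS}{\sqrt{8\pi}}\int_{\Omega_+}\frac{df}{\sqrt{\Delta(f)}}+o(1)\Bigr)\frac{X^{8}}{\sqrt{\log X}}.\]
Here $\Omega_+$ is the set of $f\in\Omega$ with $Q$ indefinite and $\Delta(f)>0$.
\end{maintheorem}

In particular, a random quadratic equation in three variables with coefficients at most $X$ is a Hasse failure with probability asymptotic to a positive multiple of $X^{-2}(\log X)^{-1/2}$.

\begin{remark}\
\begin{enumerate}[label=\upshape\arabic*.]
\item We exclude definite $Q$ because the real locus is then compact, and integral points can be missing for reasons of size alone.
\item The field $\Q(\sqrt\Delta)$ of a Hasse failure is real quadratic. The proofs show that in each of the three families this field has a limiting probability distribution on the set of real quadratic fields.
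\item Our arguments give no error terms.
\end{enumerate}
\end{remark}

\subsection{Outline of the proofs}

In Section \ref{s:mass} we recall the spinor obstruction in the following form. A Hasse failure satisfies a local condition, which we call \emph{rigidity}, at every prime. Among the everywhere rigid equations, the failures are those for which a certain global sign is $-1$. Each theorem thus asks for a count of the rigid equations, and for a proof that the sign is $-1$ half of the time.

Rigidity confines $\Delta$, essentially, to a bounded number of square classes. This accounts for the powers of $X$. The powers of $\log X$ come from the primes with $p^2\,\|\,\Delta$.
\begin{itemize}
\item In Theorem \ref{thmA}, such a prime may divide two of the coefficients. There are three ways for this to happen, and each is rigid with probability $1/4$.
\item In Theorem \ref{thmB}, such a prime is almost always rigid.
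\item In Theorem \ref{thmC}, such a prime almost always has to split in $\Q(\sqrt\Delta)$.
\end{itemize}
We first fix the more highly ramified data, and then sum over them by dominated convergence, as in the method of packets of Gamburd, Ghosh, Sarnak and Whang \cite{GGSW1,GGSW2}.

Theorem \ref{thmA} is proved in Section \ref{s:diag}. There the sign is not given by Jacobi symbols in the coefficients. We show in Lemma \ref{recip} that it varies like a quadratic residue symbol in $\Q(\sqrt\Delta)$, and deduce its equidistribution from a bilinear estimate over that field.

For Theorems \ref{thmB} and \ref{thmC} we sort the equations into classes. The failing classes carry exactly half of the Siegel mass of a rigid genus, and the resulting mass sums are evaluated in Section \ref{s:prelim}. In Section \ref{s:proofs} we pass from masses to lattice points. This uses the equidistribution of periodic $\SO(2,1)$-orbits, together with an upper bound that is uniform in the class (Proposition \ref{uniform}). Such a bound is needed because the failures are sparser than the ambient lattice by a power of $X$.

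\subsection{Motivation and history}

An indefinite nonsingular form in at least four variables represents every integer that it represents locally. For ternary forms there are spinor exceptional integers, whose theory is due to Jones and Watson \cite{JW}, Kneser \cite{Kne} and Schulze-Pillot \cite{SP}. The division of a genus into two halves goes back to these works. Borovoi and Rudnick \cite{BR} placed the phenomenon in the setting of homogeneous spaces, and Colliot-Th\'el\`ene and Xu \cite{CTX} identified it with an integral Brauer--Manin obstruction. Proposition \ref{criterion} below is a version of this known criterion.

The frequency of the obstruction has been studied for diagonal equations in \cite{Mit,San}, and for semi-integral points on them in \cite{MNS}. We know of no earlier determination of the order of magnitude in any of our three families.

Several of our tools come from Serre's problem on the density of conics with a rational point. The character sums in Lemma \ref{rigidcount} are of the kind treated by Heath-Brown \cite{HB} and, for diagonal conics, by Guo \cite{Guo}. For general conics the problem was solved in \cite{GGSW1}, by combining the mass formula with the equidistribution theorem of Eskin and Oh \cite{EO}. Section \ref{s:proofs} adapts that reduction. Finally, Lemma \ref{recip} is a form of R\'edei reciprocity, and its proof by the product formula follows the idea explained in \cite{Ste}.

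\section{Quadrics and Siegel mass}\label{s:mass}

\subsection{Rigidity and the global sign}

Let $v$ be a place of $\Q$, and let $f\in V(\Q_v)$ have $d\Delta\ne0$. Then $f(x)=Q(x-x_0)+\Delta/4d$, where $x_0=-A^{-1}b$ is the \emph{centre}. Let $\cX_f$ be the surface $f=0$, and let $H_f$ be the group $\SO(Q)$ acting about $x_0$. We write $\theta$ for the spinor norm, and $\chi_v=(\Delta,\cdot)_v$ for the Hilbert symbol.

By Witt's theorem $H_f(\Q_v)$ is transitive on $\cX_f(\Q_v)$. The stabilizer of a point is the rotation group of a plane of discriminant $\Delta$, whose group of spinor norms is $\ker\chi_v$. Hence
\[\langle x,x'\rangle_v:=\chi_v(\theta(h)),\qquad h\in H_f(\Q_v),\quad hx=x',\]
is well defined, and it equals $1$ exactly when $x'\in\Spin(Q)(\Q_v)x$. If $z$ is tangent to $\cX_f$ at $x$, we may take for $h$ the product of the reflections in $x-x'$ and $z$. This gives
\begin{equation}\label{reflect}
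\langle x,x'\rangle_v=\chi_v\bigl(Q(x-x')Q(z)\bigr)\qquad\text{if }Q(x-x')Q(z)\neq0.
\end{equation}

\begin{definition}
We say that $f\in V(\Z_p)$ is \emph{rigid at $p$} if $\cX_f(\Z_p)\neq\emptyset$ and $\langle x,x'\rangle_p=1$ for all $x,x'\in\cX_f(\Z_p)$. We say that $f\in V(\Z)$ is \emph{rigid} if it is rigid at every prime.
\end{definition}

\begin{lemma}\label{local}
Let $p$ be odd, and let $f\in V(\Z_p)$ have $d\Delta\ne0$.
\begin{enumerate}[label=\upshape\arabic*.]
\item If $p\nmid\Delta$, then $f$ is rigid at $p$.
\item If $p\mid\Delta$ and $p\nmid d$, then $f$ is rigid at $p$ if and only if $\Delta\in\Q_p^{\times2}$.
\item Let $f=Q-n$ with $p\nmid n$, and let $u_1,u_2,u_3$ be units. If $Q\simeq\langle u_1,u_2,pu_3\rangle$, then $f$ is not rigid at $p$. If $Q\simeq\langle u_1,u_2,p^2u_3\rangle$, then it is. If $Q\simeq\langle u_1,pu_2,pu_3\rangle$, then it is rigid at $p$ if and only if $nu_1$ and $\Delta$ both lie in $\Q_p^{\times2}$.
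\end{enumerate}
\end{lemma}

\begin{proof}
(1) The homogenization of $f$ is a unimodular quaternary form. Modulo $p$ it has at least $p^2+1$ projective zeros, of which at most $2p+1$ lie at infinity. So $\cX_f(\Z_p)\ne\emptyset$ by Hensel's lemma.

We may assume that $\chi_p$ is nontrivial, so that $\chi_p(a)=(-1)^{v_p(a)}$. Let $x\ne x'$ be in $\cX_f(\Z_p)$. Complete $e_1=(x,1)$ to a hyperbolic pair $e_1,e_2$ in $\Z_p^4$. Its orthogonal complement carries an anisotropic unimodular binary form $N$, whose nonzero values have even valuation. For $z$ tangent at $x$, the vector $(z,0)$ is orthogonal to $e_1$, so $Q(z)$ is a value of $N$. Write $(x',1)=\alpha e_1+\beta e_2+\nu$. Then $\alpha\beta=-N(\nu)$ and $Q(x-x')=-\beta\ne0$. If $p\mid\beta$, then $p\mid\nu$, and so $\alpha$ is a unit. In every case $v_p(\beta)$ is even, and we conclude by \eqref{reflect}.

(2) The centre is integral, so $f$ is equivalent to $x_1x_2+ux_3^2-m$ with $p\mid m$. The points $(a,m/a,0)$ are integral for $a\in\Z_p^\times\cup\{p\}$, and $\operatorname{diag}(a,a^{-1},1)$ has spinor norm $a$. Thus $f$ is rigid exactly when $\chi_p$ is trivial.

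(3) Rigidity forces $\chi_p$ to be trivial on $\theta(H_f(\Z_p))$. In the first case, products of reflections show that this group contains the units, while $\chi_p$ is ramified. In the third case the group is all of $\Q_p^\times$, and $\cX_f(\Z_p)\neq\emptyset$ exactly when $nu_1$ is a square. In the second case $\cX_f(\Z_p)$ is nonempty, and $x_3\mapsto px_3$ maps it into the set of integral zeros of $\langle u_1,u_2,u_3\rangle-n$, to which (1) applies.
\end{proof}

\begin{example}\label{ex17}
The polynomial $n(x_1^2-17x_2^2+17^2x_3^2-1)$ is rigid, and $\Q(\sqrt\Delta)=\Q(\sqrt{17})$. To check this we may take $n=1$. By Lemma \ref{local}(1), and since $17$ is a $2$-adic square, only $p=17$ needs attention. There every integral zero has $x_1\equiv\pm1$. For $x\neq(1,0,0)$, formula \eqref{reflect} gives $\langle(1,0,0),x\rangle_{17}=\chi_{17}(2-2x_1)$. If $x_1\equiv-1$, then $2-2x_1$ is a square. If $x_1\equiv1$, it is a square times the norm $17^2x_3^2-17x_2^2$.
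\end{example}

Let $f\in V(\Z)$ be rigid, with $Q$ indefinite and $\Delta>0$. By the Hasse--Minkowski theorem there is a point $x^*\in\cX_f(\Q)$. Choose $x_p\in\cX_f(\Z_p)$ for each $p$, and put
\[\sgn(f)=\prod_p\langle x^*,x_p\rangle_p.\]
This is independent of the $x_p$ by rigidity, and of $x^*$ by Hilbert reciprocity.

\begin{proposition}\label{criterion}
Let $f\in V(\Z)$ have $d\Delta\ne0$ and $Q$ indefinite. Then $f$ is a Hasse failure if and only if $\Delta$ is a positive nonsquare, $f$ is rigid, and $\sgn(f)=-1$.
\end{proposition}

\begin{proof}
We may assume that every $\cX_f(\Z_p)$ is nonempty. Fix $x^*\in\cX_f(\Q)$. We claim that $\cX_f(\Z)\ne\emptyset$ if and only if some $(x_v)\in\cX_f(\R)\times\prod_p\cX_f(\Z_p)$ satisfies $\prod_v\langle x^*,x_v\rangle_v=1$.

Necessity is Hilbert reciprocity. For the converse we use Proposition \ref{bg-arith}. There is $a\in\Q^\times$ with $\chi_v(a)=\langle x^*,x_v\rangle_v$ for all $v$, and $a$ is the spinor norm of some $\gamma\in H_f(\Q)$. Then $x_v\in\Spin(Q)(\Q_v)\gamma x^*$ for every $v$. So the open set of $g\in\Spin(Q)(\A_{\rm fin})$ for which $g\gamma x^*$ is integral is nonempty. By strong approximation it contains a rational point, which proves the claim.

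If $f$ is not rigid, or if $\Delta<0$, the product takes both values as $(x_v)$ varies. If $\Delta$ is a square it is always $1$. In the remaining case it equals $\sgn(f)$.
\end{proof}

\subsection{The mass of the failing classes}

We treat Theorems \ref{thmB} and \ref{thmC} together, with the following notation.
\begin{enumerate}
\item[(B)] $W$ is the space of ternary forms, $G=\SL_3$, and the \emph{level} is $t=d$. The words rigid, sign and failure refer to $Q-n$, and $\Delta=-4nd$.
\item[(C)] $W=V$, $G=\SL_3\ltimes\mathbb G_a^3$, and the \emph{level} is $t=(d,\Delta)$.
\end{enumerate}
The group $G$ acts on $W$ by $gf=f\circ g^{-1}$ and preserves the level. For $d\ne0$ the level set $W_t$ is a homogeneous space of $G$, and the stabilizer of $f$ is $H_f$. The relation $df=d\omega_t\,dt$ defines an invariant gauge form on $W_t$, and hence measures $\omega_{t,v}$.

Put $\Gamma=G(\Z)$. A \emph{class} is a $\Gamma$-orbit of integral points with $Q$ indefinite. A \emph{genus} consists of the classes in one $G(\widehat\Z)$-orbit. The \emph{mass} of the class of $f$ is
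\[M(f)=\Vol\bigl(H_f(\Z)\backslash H_f(\R)\bigr)\big/\Vol\bigl(\Gamma\backslash G(\R)\bigr),\]
where $H_f(\Z)=H_f(\R)\cap\Gamma$ and the Haar measures have quotient $\omega_{t,\infty}$. Let $\fM(t)$ be the total mass of the classes of Hasse failures of level $t$. It vanishes unless $\Delta$ is a positive nonsquare.

Let $\ve_p(Q)$ be $1$ if $Q$ is isotropic over $\Q_p$, and $-1$ otherwise. Let $\rho_p^+(t)$ and $\rho_p^-(t)$ be the integrals of $1$ and of $\ve_p$, against $\omega_{t,p}$, over the rigid part of $W_t(\Z_p)$.

\begin{proposition}\label{mass}
If $\Delta$ is a positive nonsquare, then
\[\fM(t)=\frac12\Bigl(\prod_p\rho^+_p(t)+\prod_p\rho_p^-(t)\Bigr).\]
\end{proposition}

\begin{proof}
Let $f$ be rigid of level $t$, and put $K=H_f(\A_{\rm fin})\cap G(\widehat\Z)$. Every $h\in H_f(\A_{\rm fin})$ can be written as $\gamma^{-1}k$ with $\gamma\in G(\Q)$ and $k\in G(\widehat\Z)$. By the Hasse--Minkowski theorem, $h\mapsto f_h:=\gamma f=kf$ is a bijection from $H_f(\Q)\backslash H_f(\A_{\rm fin})/K$ to the set of classes in the genus of $f$. Since $G$ has Tamagawa number $1$, we have
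\[M(f_h)=\Vol\bigl(H_f(\Q)\backslash H_f(\Q)hKH_f(\R)\bigr)\prod_p\omega_{t,p}(G(\Z_p)f),\]
the volume being taken in Tamagawa measure. These volumes add up to $2$.

The surface of $f_h$ has the rational point $\gamma x^*$ and the local integral points $\gamma h_px_p$. Hence $\sgn(f_h)=\psi(h)\sgn(f)$, where $\psi=\prod_v\chi_v\circ\theta$. This is a nontrivial character of $H_f(\A)$, trivial on $H_f(\Q)$, $H_f(\R)$ and $K$. It follows that the failures in the genus have total mass $\prod_p\omega_{t,p}(G(\Z_p)f)$.

Finally, a family of $G(\Z_p)$-orbits in the sets $W_t(\Z_p)$ comes from a genus if and only if $\prod_p\ve_p=1$. This follows from the classification of rational ternary forms and strong approximation for $G$. Summing over the families of rigid orbits with the weight $\frac12(1+\prod_p\ve_p)$ gives the result.
\end{proof}

\subsection{Computation of local densities}

Write $\sigma_p(t)=\omega_{t,p}(W_t(\Z_p))$, so that $|\rho_p^-|\le\rho_p^+\le\sigma_p$. The implied constants in the next lemma are absolute.

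\begin{lemma}\label{dens}
Put $i=v_p(d)$ and $k=v_p(\Delta)$.
\begin{enumerate}[label=\upshape\arabic*.]
\item In case \textup{(B)} we have $\sigma_p\ll1$, and $\sigma_p=1-p^{-3}$ if $p\nmid 2d$. The numbers $\rho_p^\pm$ depend only on $d\Z_p^{\times2}$. For $p\nmid2n$ and $i=0,1,2$ they equal $1-p^{-3}$, $0$ and $1+O(1/p)$ respectively.
\item In case \textup{(C)} we have $\sigma_p\ll\min(p^{5i/6},p^k)$, and $\rho_p^\pm$ depend only on $i$ and $\Delta\Z_p^{\times2}$. Let $p$ be odd.
\begin{enumerate}[label=\upshape\alph*.]
\item If $i=0$, then $\rho_p^\pm=1-p^{-3}$ when $k=0$ or $\Delta\in\Q_p^{\times2}$, and $\rho_p^\pm=0$ otherwise.
\item If $i=1$, then $\sigma_p\ll1$. If also $k=0$, then $\rho_p^+=1+O(1/p)$ and $\rho_p^-=(\frac\Delta p)\rho_p^+$.
\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
For $\lambda\in\Z_p^\times$ and $g\in\GL_3(\Z_p)$ of determinant $\nu$, the map $f\mapsto\lambda f\circ g$ preserves Haar measure, rigidity and $\ve_p$. It sends $(d,\Delta)$ to $(\lambda^3\nu^2d,\lambda^4\nu^2\Delta)$. This proves the invariance statements, where in case (B) we take $\lambda=1$. It also shows that $\sigma_p(d)$ depends only on $i$, and $\sigma_p(d,\Delta)$ only on $i$ and $\Delta\Z_p^{\times2}$.

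Suppose that $A$ has elementary divisors $p^{t_1}\mid p^{t_2}\mid p^{t_3}$. There are $O(p^{2(t_3-t_1)})$ possibilities for the lattice $A^{-1}\Z_p^3$. The symmetric matrices that map a given one into $\Z_p^3$ have measure $p^{-t_1-2t_2-3t_3}$. Summing over the types, we find that the forms with $v_p(d)=i$ have measure $O(p^{-i})$, and that for $p$ odd those of type $(0,1,1)$ have measure $O(p^{-3})$. By the invariance, $\sigma_p(d)\ll1$ and $\sigma_p(d,\Delta)\ll p^k$.

Let $p$ be odd. If $p\nmid d$, then $\sigma_p(d)=p^{-5}|\SL_3(\mathbb F_p)|/|\SO_3(\mathbb F_p)|=1-p^{-3}$. The forms of rank two modulo $p$ are smooth points of the hypersurface $d=0$. Among them $\frac12(p^2+p+1)p(p-1)(p\pm1)$ are split and nonsplit, respectively. So if $p\mid d$, each kind contributes $\frac12+O(1/p)$ to $\sigma_p(d)$. Part (1) now follows from Lemma \ref{local}, since $\langle u_1,u_2,p^2u_3\rangle$ is isotropic.

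In case (C), eliminating $c$ gives, for every $p$,
\[\sigma_p(d,\Delta)=|4d|_p^{-1}\int\Vol\{b\in\Z_p^3:\ b^t\adj(A)b\equiv-\Delta\bmod 4d\}\,d\omega_{d,p}(Q).\]
The content of the form $b^t\adj(A)b$ has valuation at most $\frac23i+O(v_p(2))$. After removing the content and changing the basis, the form has a unit coefficient of $b_1^2$. A monic quadratic congruence modulo $p^l$ holds on a set of measure at most $2p^{-l/2}$. Hence the inner volume is $O(p^{-i/6})$, and $\sigma_p\ll p^{5i/6}$.

Statement (a) follows from the displayed formula and Lemma \ref{local}. For (b), take $A=\operatorname{diag}(u_1,u_2,pu_3)$. The congruence becomes $u_1u_2b_3^2\equiv-\Delta\pmod p$, which has at most two solutions. When $k=0$ it has two if $\ve_p(Q)=(\frac\Delta p)$ and none otherwise, and rigidity is automatic.
\end{proof}

\section{Preliminary asymptotics}\label{s:prelim}

Let $E$ be a real quadratic field. Let $W(E,p)$ be the set of elements of $W(\Z_p)$ that are rigid at $p$ and have $\Delta\in\operatorname{disc}(E)\Q_p^{\times2}$. In case (B), let $I_p^+(E)$ and $I_p^-(E)$ be the integrals of $|d|_p^{-1/2}$ and $\ve_p|d|_p^{-1/2}$ over this set. In case (C), let $I_p(E)$ be the integral of $|\Delta|_p^{-1/2}$ over it. We define
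\begin{align}
\fS_n&=\sum_E\Bigl(\prod_p2I_p^+(E)+\prod_p2I_p^-(E)\Bigr),\label{Sn}\\
\fS&=\sum_E\prod_p2\Bigl(1-\frac1p\Bigr)^{-1/2}I_p(E),\label{S}
\end{align}
the products being taken in increasing order of $p$.

\begin{proposition}\label{sums}
The expressions \eqref{Sn} and \eqref{S} converge to positive numbers.
\begin{enumerate}[label=\upshape\arabic*.]
\item In case \textup{(B)}, $\sum_{|d|\le Y}\fM(d)\sim\fS_n\sqrt Y$.
\item In case \textup{(C)}, for either sign, the sum of $\fM(d,\Delta)$ over $0<\pm d\le Y$ and $0<\Delta\le Z$ is $O(Y\sqrt{Z/\log Z})$ for all $Y>0$ and $Z\ge2$. As $Y,Z\to\infty$ it is asymptotic to
\[\sqrt{2/\pi}\;\fS\,Y\sqrt{Z/\log Z}.\]
The levels with $\gcd(d,\Delta)>Z^{1/4}$ contribute $o(Y\sqrt{Z/\log Z})$.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with (2). Write $\Delta=ew^2$ with $e>1$ squarefree. Let $\chi$ be the quadratic character of $E=\Q(\sqrt e)$, and put $\chi^+=1$, $\chi^-=\chi$. Let $s(w)$ be the indicator function of the integers all of whose prime factors split in $E$. By Lemma \ref{dens}, the double Dirichlet series of $a^\pm(d,w)=\prod_p\rho_p^\pm(d,ew^2)$ has the Euler factors
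\[P_p^\pm(x,y)=\sum_{i,j\ge0}\rho_p^\pm(p^i,ep^{2j})x^iy^j,\]
and $a^\pm$ does not depend on the sign of $d$. So $a^\pm$ is the Dirichlet convolution of $\chi^\pm(d)s(w)$ with a function $h^\pm(d,w)$ whose Euler factors are
\[F_p^\pm=(1-\chi^\pm(p)x)(1-s(p)y)P_p^\pm.\]
Give $\sum c_{ij}x^iy^j$ the norm $\sum|c_{ij}|p^{-0.95(i+j)}$. The terms of $P_p^\pm$ with $i,j\ge1$ have norm $O(p^{-16/15})$, by the bound $\sigma_p\ll p^{5i/6}$. For the other terms we use (a), (b) and the bound $\sigma_p\ll p^k$ of Lemma \ref{dens}. This gives
\[\|F^\pm_p-1\|\ll p^{-16/15}\quad(p\nmid2e),\qquad\|F^\pm_p\|\ll p^{-0.9}\quad(p\mid 2e).\]
Therefore
\begin{equation}\label{hbound}
\sum_{d,w}|h^\pm(d,w)|(dw)^{-0.95}\ll e^{-0.85}.
\end{equation}

We now open the convolution and apply Lemma \ref{bg-mult}. By \eqref{hbound} we have, uniformly in $e$ and $T\ge1$,
\begin{equation}\label{dom}
\sum_{d\le Y,\,w\le T}a^+(d,w)\ll e^{-0.8}\,YT/\sqrt{\log2T}.
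\end{equation}
For fixed $e$, dominated convergence in the variables of $h^+$ shows that this sum is $(\kappa_e+o(1))YT/\sqrt{\pi\log T}$, where
\[\kappa_e=\prod_p(1-1/p)^{3/2}P_p^+(1/p,1/p).\]
The corresponding sum of $a^-$ is $o(YT/\sqrt{\log T})$, because $\chi$ has bounded partial sums. So is the sum of $a^+$ over the pairs with $\gcd(d,w)\gg_e T^{1/4}$. Indeed, once the variables of $h^+$ are fixed, there are only $O(YT^{3/4})$ such pairs.

Take $T=\sqrt{Z/e}$, and note that $\gcd(d,\Delta)\le e\gcd(d,w)^2$. The bound \eqref{dom} is then $O(e^{-1.2}Y\sqrt{Z/\log Z})$, so we may sum over $e$ term by term. Integrating along the level sets gives
\[I_p(E)=\tfrac12|2|_p\,|e|_p^{1/2}(1-1/p)^2P_p^+(1/p,1/p),\]
and hence $\frac12\sum_e\kappa_ee^{-1/2}=\fS$. Together with Proposition \ref{mass}, this proves (2).

For (1), write $|d|=ew^2$ with $e$ squarefree, where $nd<0$ and $e|n|$ is not a square. The Euler factors $P^\pm_p(y)$ in the variable $w$ satisfy
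\[\|(1-y)P_p^\pm-1\|\ll p^{-1.9}\quad(p\nmid2ne),\qquad\|P_p^\pm\|\ll_n p^{-0.95}\quad(p\mid2ne).\]
So the sum of $\prod_p\rho_p^\pm$ over $w\le T$ is $O_n(e^{-0.85}T)$. For fixed $e$ it is $(\kappa_e^\pm+o(1))T$, with $\kappa_e^\pm=\prod_p(1-1/p)P_p^\pm(1/p)$. As before $\frac12\kappa_e^\pm e^{-1/2}=\prod_p2I_p^\pm(E)$, now with $E=\Q(\sqrt{e|n|})$. Summing over $e$ gives (1).

All terms of \eqref{Sn} and \eqref{S} are nonnegative. For $E=\Q(\sqrt{17})$, each $W(E,p)$ contains a neighbourhood of the point given by Example \ref{ex17}. So all $I_p(E)$ and $I_p^+(E)$ are positive, and $\fS>0$. The term of this field in \eqref{Sn} can vanish only if $\prod_pI_p^-/I_p^+=-1$. Each ratio would then be $\pm1$, and thus equal to the invariant $\ve_p$ of the example. But these invariants have product $1$. Hence $\fS_n>0$.
\end{proof}

\section{Asymptotics for diagonal forms}\label{s:diag}

Throughout this section $L=\log X$, implied constants may depend on $n$, and $\{i,j,k\}=\{1,2,3\}$.

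Let $\sum a_ix_i^2-n$ be a Hasse failure. By Lemma \ref{local}(3), no prime $p\nmid2n$ divides $a_1a_2a_3$ exactly once. We may therefore write, in a unique way,
\[a_i=r_i\,u_ju_k\,w_i^2,\qquad R=|r_1r_2r_3|,\qquad U=u_1u_2u_3.\]
Here $u_i,w_i\ge1$, the product $Uw_1w_2w_3$ is squarefree and prime to $q:=8|n|R$, and $p^3\mid R$ for every prime $p\mid R$ with $p\nmid 2n$. Moreover the $r_i$ are not all of one sign, and $E=\Q(\sqrt{-nr_1r_2r_3})$ is a real quadratic field. We call a triple $r$ with these properties \emph{admissible}, and write $\chi$ for the character of $E$. The sum of $R^{-2/5}$ over the admissible triples converges.

Put $f_u=\sum r_iu_ju_kx_i^2-n$. The substitution $x_i\mapsto w_ix_i$ and Lemma \ref{local} show that neither rigidity nor the sign depends on $w$. Let $\cU(r)$ be the set of triples $u$ as above for which $f_u$ is rigid. By Lemma \ref{local}, rigidity at the primes not dividing $q$ means that
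\begin{equation}\label{conds}
\chi(p)=1\quad\text{and}\quad\leg{nr_iu_ju_k}{p}=1\qquad\text{for all $i$ and all }p\mid u_i.
\end{equation}
Rigidity at the primes dividing $q$ depends only on the square classes of the $u_i$ modulo $q$.

\subsection{The rigid equations}

Let $g(U)$ be either $1$ or $\prod_{p\mid U}(1+3/p)^{-1}$. For fixed $s_1,s_2,s_3>0$ put
\[Z_g(s)=\sum_{u\in\cU(r)}g(U)\prod_iu_i^{-1-s_i/L}.\]

\begin{lemma}\label{rigidcount}
We have $Z_g(1,1,1)\ll R^{1/10}L^{3/4}$, uniformly in $r$. For fixed $r$ there is a constant $\kappa_g(r)\ge0$, which is positive if $(1,1,1)\in\cU(r)$, such that
\[Z_g(s)=\bigl(\kappa_g(r)(s_1s_2s_3)^{-1/4}+o(1)\bigr)L^{3/4}.\]
\end{lemma}

\begin{proof}
Trivially $Z_g\ll L^3$, so we may assume that $R\le L^{30}$. Condition \eqref{conds} implies
\begin{equation}\label{prodcond}
\prod_i\leg{nr_iu_ju_k}{u_i}=1.
\end{equation}
For the upper bound, let $\xi(u)$ be the indicator function of \eqref{prodcond}, and discard the conditions at the primes dividing $q$. For the asymptotic formula, let $\xi(u)$ include these conditions as well. By quadratic reciprocity, $\xi$ is a linear combination of products $\prod_i\psi_i(u_i)$ of real characters modulo $q$. The coefficients are bounded, and in the first case so is the number of terms.

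Writing $u_i=m_im_i'$, we have to evaluate
\begin{equation}\label{expand}
\sum_{m,m'}\xi(u)\frac{g(U)}{2^{\omega(U)}}\prod_iu_i^{-1-s_i/L}\leg{nr_iu_ju_k}{m_i}.
\end{equation}
Here $U$ is squarefree and composed of primes from $\mathcal P=\{p\nmid q:\chi(p)=1\}$, and $\omega(U)$ is the number of its prime factors. Call a variable \emph{large} if it exceeds $L^{200}$, and divide the sum according to which of the six variables are large.

If $m_i$ and $m_j'$ are both large for some $i\neq j$, we apply Lemma \ref{bg-HB} to the symbol $(m_j'/m_i)$ in dyadic ranges. These terms contribute $O(L^{6-200/32})=o(1)$.

By Lemma \ref{bg-mult}(1), when we sum absolute values, a large variable costs a factor $L^{1/4}(\log L)^{O(1)}$ and any other variable costs $O(\log L)$. So the ranges with at most two large variables contribute $O(L^{1/2+o(1)})$. In the remaining ranges either no $m_i$ is large or no $m_i'$ is large. By \eqref{prodcond}, the summand is unchanged when $m$ and $m'$ are interchanged. Up to the same error, \eqref{expand} is therefore twice its part with all $m_i\le L^{200}$ and $m'$ unrestricted.

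Fix such an $m$ and one term of $\xi$. The sum over $m'$ is the Euler product
\[\prod_{p\in\mathcal P,\ p\nmid m_1m_2m_3}\Bigl(1+\frac{g(p)}2\sum_i\psi_i'(p)p^{-1-s_i/L}\Bigr),\qquad\psi_i'=\psi_i\cdot\leg{\cdot}{m_jm_k}.\]
If $m\ne(1,1,1)$, then for some $i$ both $\psi_i'$ and $\psi_i'\chi$ are nonprincipal, of modulus $L^{O(1)}$. Lemma \ref{bg-mult}(1) then bounds the product by $L^{1/2+o(1)}$, and the sum over $m$ costs only $(\log L)^{O(1)}$.

It remains to consider $m=(1,1,1)$. The product is then $O((\log q)^{O(1)}L^{3/4})$, which proves the uniform bound. For fixed $r$ it is $O(L^{1/2})$ unless every $\psi_i$ is $1$ or $\chi$. In that case it is asymptotic to $C\prod_i(L/s_i)^{1/4}$, with $C>0$ independent of $s$ and of the $\psi_i$. The coefficients of these terms in $\xi$ add up to the mean value of $\xi$ on the residue classes with all $\chi(u_i)=1$. This mean is positive if $\xi(1,1,1)=1$.
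\end{proof}

Place the weight $L^{-3/4}g(U)/U$ at the point $\tau=(\log u_i/L)_i$, for each $u\in\cU(r)$. By the continuity theorem for Laplace transforms, these measures converge vaguely on $[0,\infty)^3$ to
\begin{equation}\label{limit}
\kappa_g(r)\,\Gamma(1/4)^{-3}(\tau_1\tau_2\tau_3)^{-3/4}\,d\tau.
\end{equation}

\subsection{Variation of the sign}

Fix $r$, and write $E=\Q(\sqrt e)$. Let $\ff$ be a power of $q$, divisible by $q^2$, and so large that every totally positive unit of $E$ congruent to $1$ modulo $\ff$ is a square. This is possible because a generator of the totally positive units has even order modulo a large power of $2$. Below, $\fu_i$ denotes any integral ideal of $E$ of norm $u_i$.

\begin{lemma}\label{recip}
Let $u=(u_1,u_2,u_3)$ and $\tilde u=(u_1,u_2,\tilde u_3)$ lie in $\cU(r)$. Suppose that $\tilde\fu_3=\mu\fu_3$, with $\mu\in E$ totally positive and $\mu\equiv1\bmod\ff$. Then
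\[\sgn(f_{\tilde u})=\leg{\mu}{\fu_1\fu_2}\sgn(f_u),\]
where the symbol is the quadratic residue symbol of $E$.
\end{lemma}

\begin{proof}
If $\mu$ is rational then $\mu=1$, so we assume that it is not. Put $m=\Nm\mu=\tilde u_3/u_3$. If $f_u$ has coefficients $(a_1,a_2,a_3)$, then $f_{\tilde u}$ has coefficients $(ma_1,ma_2,a_3)$. Let $\delta=-a_1a_2$ and $K=\Q[T]/(T^2-\delta)$.

By \eqref{conds}, $\delta$ is a square in $\Q_p$ for $p\mid u_3\tilde u_3$, and $m$ is a square for $p\mid u_1u_2$. Also $m$ is a square at infinity and at the primes dividing $q$. At all other primes $m$ and $\delta$ are units. Hence $m=\Nm\alpha$ for some $\alpha\in K$, and we may take $\alpha\notin\Q$.

Identify the $(x_1,x_2)$-plane with $K$, so that $a_1x_1^2+a_2x_2^2$ is $a_1$ times the norm. Multiplication by $\alpha$ then maps $\cX_{f_{\tilde u}}$ to $\cX_{f_u}$ by a rational isometry. For each $p$ that does not split in $E$, we choose $\alpha_p\in K\otimes\Q_p$ of norm $m$ preserving the lattice $\Z_p^2$. For $p\mid q$ we take the square root of $m$ in $\Z_p$ that is close to $1$. For $p\nmid q$ we take any unit of norm $m$. Since $\alpha_p$ maps $\cX_{f_{\tilde u}}(\Z_p)$ onto $\cX_{f_u}(\Z_p)$, we get
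\begin{equation}\label{ratio}
\sgn(f_{\tilde u})\sgn(f_u)=\prod_{p\text{ not split}}\chi_p\bigl(\theta(\alpha/\alpha_p)\bigr).
\end{equation}
Here the rotation by $\zeta=\beta/\bar\beta$ has spinor norm $\Nm\beta$, which is $2+\Tr\zeta$ if $\zeta\ne-1$.

In the algebra $F=\Q[T]/(T^2-m)$, with $\sqrt m$ the class of $T$, consider
\[\hat\alpha=\Tr\alpha+2\sqrt m=(\alpha+\sqrt m)^2/\alpha,\qquad\hat\mu=\Tr\mu+2\sqrt m=(\mu+\sqrt m)^2/\mu.\]
Their norms to $\Q$ lie in $\delta\Q^{\times2}$ and $e\Q^{\times2}$ respectively. Let $c_v$ be the product of the Hilbert symbols $(\hat\alpha,\hat\mu)$ over the places of $F$ above $v$. Then $\prod_vc_v=1$. We compute each factor.

Suppose that $v$ splits in $E$; this includes $v=\infty$. Then $\hat\mu$ is a square times the image $\mu_v\in\Q_v$ of $\mu$ under either embedding. The projection formula gives $c_v=(\delta,\mu_v)_v$. If $v=p\mid u_1u_2$, this is $(\mu/\mathfrak p)$, where $\mathfrak p$ is the prime factor of $\fu_1\fu_2$ above $p$. Otherwise it is $1$, since one of $\delta,\mu_v$ is a square or both are units at an odd prime.

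Suppose that $p\nmid q$ is inert in $E$. If $\delta$ is a square in $\Q_p$, let $\alpha_1\in\Q_p$ be a component of $\alpha$. In the same way $c_p=(\alpha_1,e)_p=(-1)^{v_p(\alpha_1)}$, and this equals $\chi_p(\theta(\alpha/\alpha_p))$. If $\delta$ is not a square, then $K\otimes\Q_p\simeq E\otimes\Q_p$, so $\chi_p(\theta(\alpha/\alpha_p))=1$. In this case $\alpha$ and $\mu$ are units. Thus $\hat\alpha$ and $\hat\mu$ have even valuations, and $c_p=1$ as well.

Suppose that $p\mid q$ does not split in $E$. Evaluate $\hat\alpha$ and $\hat\mu$ at $\sqrt m=\alpha_p$. The congruence on $\mu$ makes $\hat\mu$ and $\alpha_p$ squares in $\Q_p$. Hence
\[c_p=(\hat\alpha,\hat\mu)_p(\delta\hat\alpha,e\hat\mu)_p=(\delta\hat\alpha,e)_p=(\delta,e)_p\,\chi_p\bigl(\theta(\alpha/\alpha_p)\bigr).\]
The product of $(\delta,e)_p$ over these primes is $1$, because the symbol is trivial at all other places. Comparing $\prod_vc_v=1$ with \eqref{ratio} completes the proof.
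\end{proof}

\begin{lemma}\label{half}
For fixed $r$ and $s$,
\[\sum_{u\in\cU(r)}\sgn(f_u)g(U)\prod_iu_i^{-1-s_i/L}=o(L^{3/4}).\]
\end{lemma}

\begin{proof}
By Lemma \ref{rigidcount} and \eqref{limit}, it is enough to treat the terms with $u_1,u_3\in[X^\eta,X^{1/\eta}]$, for each fixed $\eta>0$. We replace the sum over $u$ by a sum over the ideals $\fu_1,\fu_2,\fu_3$, with weight $2^{-\omega(U)}$.

By Lemma \ref{recip} and the choice of $\ff$, the sign extends to a function $S(\fu_1,\fu_2,\fu_3)=\pm1$ on all triples with $U$ squarefree and prime to $q$, in such a way that
\begin{equation}\label{Srule}
S(\fu_1,\fu_2,\mu\fu_3)=\leg{\mu}{\fu_1\fu_2}S(\fu_1,\fu_2,\fu_3)
\end{equation}
for totally positive $\mu\equiv1\bmod\ff$. We put $S$ in place of the sign, and then expand the condition $u\in\cU(r)$ as in \eqref{expand}. Each $\fu_i$ is thereby written as a product of two ideals.

One factor $\fa$ of $\fu_1$ and one factor $\fc$ of $\fu_3$ have norm at least $X^{\eta/2}$. Fix the other four ideals and a term of $\xi$, and restrict $\Nm\fa$ and $\Nm\fc$ to dyadic ranges. Fix also the narrow ray class of $\fc$ modulo $\ff$, and an integral ideal $\fb$ in the inverse class. Then $\fb\fc$ has a totally positive generator $\nu\equiv1\bmod\ff$ whose conjugates are $O(\sqrt{\Nm\fc})$. After fixing and removing the greatest common divisor of $\fa$ and $\Nm\fb$, we may assume that these are coprime.

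By \eqref{Srule}, $S$ is now $(\nu/\fa)$ times a function of $\fa$ and a function of $\fc$. The only other factors that involve both ideals are the Jacobi symbols in \eqref{expand} and the condition that $\Nm\fa$ and $\Nm\fc$ be coprime. Since $\Nm\fc$ is fixed modulo $4$, together they equal $(\Nm\nu/\Nm\fa)^\kappa$ times a function of $\fa$, with $\kappa\in\{1,2\}$. Lemma \ref{bg-bilinear} therefore saves a power of $X$ depending only on $\eta$. The remaining summations cost $L^{O(1)}$.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

By Proposition \ref{criterion}, $N_n(X)$ counts the triples $(r,u,w)$ with $r$ admissible, $u\in\cU(r)$, $\sgn(f_u)=-1$ and
\[w_i\le T_i:=(X/|r_i|u_ju_k)^{1/2},\]
where $w_1w_2w_3$ is squarefree and prime to $qU$. The number of choices for $w$ is at most $T_1T_2T_3=X^{3/2}R^{-1/2}U^{-1}$, and is zero unless all $u_i\le X$. By Lemma \ref{rigidcount}, a given $r$ contributes $O(R^{-2/5}X^{3/2}L^{3/4})$. We may therefore pass to the limit for each $r$ separately.

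Let $\mathcal T$ be the region of $[0,\infty)^3$ in which all $\tau_j+\tau_k\le1$. By \eqref{limit} with $g=1$, the $u$ with some $u_ju_k>X^{1-\eta}$ contribute at most $(\epsilon(\eta)+o(1))X^{3/2}L^{3/4}$, where $\epsilon(\eta)\to0$ as $\eta\to0$. For the other $u$, M\"obius inversion shows that the number of $w$ is
\[T_1T_2T_3\bigl(\lambda(q)g(U)+O(X^{-\eta'})\bigr),\qquad\lambda(q)=\prod_{p\mid q}\Bigl(1-\frac1p\Bigr)^3\prod_{p\nmid q}\Bigl(1-\frac1p\Bigr)^3\Bigl(1+\frac3p\Bigr),\]
with some $\eta'>0$ and $g(U)=\prod_{p\mid U}(1+3/p)^{-1}$. By Lemmas \ref{rigidcount} and \ref{half}, the $u$ of sign $-1$ have one half of \eqref{limit} as their limiting measure. The theorem follows, with
\begin{equation}\label{cn}
c_n=\frac1{2\,\Gamma(1/4)^3}\int_{\mathcal T}\frac{d\tau}{(\tau_1\tau_2\tau_3)^{3/4}}\ \sum_{r\text{ admissible}}\frac{\lambda(8|n|R)\,\kappa_g(r)}{\sqrt R}.
\end{equation}
The term $r=(n,-17n,17^2n)$ is positive by Example \ref{ex17}. \qed

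\section{Proofs of Theorems \ref{thmB} and \ref{thmC}}\label{s:proofs}

Fix an indefinite real form $Q_0$ with $d(Q_0)=1$, and put $H=\SO(Q_0)(\R)$. For a real level $t$ with $d\ne0$, let $f_t=d^{1/3}Q_0$ in case (B) and $f_t=d^{1/3}Q_0+\Delta/4d$ in case (C). The map $g\mapsto gf_t$ identifies $G(\R)/H$ with the indefinite part of $W_t(\R)$.

Under $f\mapsto\lambda f$, both $d$ and the gauge form are multiplied by $\lambda^3$. In case (C) the gauge form is also unchanged when a constant is added to $f$. So we can fix Haar measures such that $\Gamma\backslash G(\R)$ has volume $1$ and $\omega_{t,\infty}=|d|\,dg/dh$ for every $t$.

The class of $f=g_ff_t$ determines a periodic orbit $\Gamma g_fH$, of volume $|d|M(f)$. Let $\mu_f$ be its invariant probability measure. For a measurable function $\Psi\geq0$ on $G(\R)$, unfolding gives
\begin{equation}\label{unfold}
\sum_{f'\in\Gamma f}\int_H\Psi(g_{f'}h)\,dh=|d|M(f)\int\sum_{\gamma\in\Gamma}\Psi(\gamma y)\,d\mu_f(y).
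\end{equation}

\subsection{Equidistribution of classes}

We call a class \emph{generic} if the content of $Q$ is at most $|d|^{1/4}$ in case (B), and if $\gcd(d,\Delta)\le|d|^{1/2}$ in case (C). Let $\phi\ge0$ be continuous and compactly supported on the open subset of $W(\R)$ where $Q$ is nonsingular and indefinite. Put $J(t)=\int\phi\,d\omega_{t,\infty}$. This is a continuous function of $t$, compactly supported in $d\ne0$. If $f$ has level $t$, we write $t_X$ for the level of $f/X$.

\begin{proposition}\label{equi}
As $X\to\infty$ we have, uniformly over the generic classes,
\[\sum_{f'\in\Gamma f}\phi(f'/X)=M(f)X^3\bigl(J(t_X)+o(1)\bigr).\]
\end{proposition}

\begin{proof}
We first show that $\mu_f$ tends to Haar measure along any sequence of generic classes with $|d|\to\infty$. As an $H^\circ$-module, the quotient of the Lie algebra of $G(\R)$ by that of $H$ is irreducible of dimension $5$ in case (B). In case (C) it is the sum of this module and $\R^3$. So a proper connected subgroup of $G(\R)$ containing $H^\circ$ is $H^\circ$ or, in case (C), one of $H^\circ\ltimes\R^3$ and $\SL_3(\R)$.

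Suppose that the convergence fails. By Proposition \ref{bg-MS}, after passing to a subsequence and changing representatives, all the groups $H_f(\R)^\circ$ lie in one conjugate of such a subgroup. There are then two possibilities.
\begin{enumerate}[label=\upshape\roman*.]
\item We have $Q=aQ_*$ with $a\in\Z$ and $Q_*$ a fixed primitive form. Then $|a|\asymp|d|^{1/3}$, and in case (C) $a^2$ divides both $d$ and $\Delta$.
\item We are in case (C), and the centre is a fixed rational point $x_*$. Then $\Delta/4d=f(x_*)$ has bounded denominator.
\end{enumerate}
Both contradict genericity.

To prove the proposition, consider a sequence of generic classes and of values $X\to\infty$. The sum and $J(t_X)$ both vanish unless $t_X$ lies in a fixed compact subset of $d\ne0$. So we may assume that $t_X$ converges in this set. Choose a continuous $\beta\ge0$ on $G(\R)$, with $\int_H\beta(gh)\,dh=1$ for all $g$, whose support is proper over $G(\R)/H$. The functions $\Psi(g)=\phi(gf_{t_X})\beta(g)$ converge uniformly and are supported in one compact set. Hence \eqref{unfold} equals $|d|M(f)(\int\Psi\,dg+o(1))$. Since $|d|\int\Psi\,dg=X^3J(t_X)$, the result follows.
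\end{proof}

\subsection{A uniform bound}

\begin{lemma}\label{ball}
Uniformly in $P\in\SL_3(\R)$ and $T>0$, the number of $\gamma\in\SL_3(\Z)$ with $\|P\gamma\|\le T$ is $O(T^6)$.
\end{lemma}

\begin{proof}
We may assume that the columns of $P$ form a reduced basis, with lengths $\lambda_1\le\lambda_2\le\lambda_3$ and $\lambda_1\lambda_2\lambda_3\asymp1$. The rows of $\gamma$ then satisfy $|z_i|\ll T_i:=T/\lambda_i$, and we may assume that $T_3\gg1$.

Given $z_2$ and $z_3$, the row $z_1$ lies in a coset of $\Z z_2+\Z z_3$. This leaves $O(T_1^2/|y|)$ choices, where $y=z_2\times z_3$. Given $z_3$, the vector $y$ is a primitive vector of length $O(T_2|z_3|)$ in the plane lattice $z_3^\perp\cap\Z^3$, which has covolume $|z_3|$. Each $y$ comes from $O(T_2/|z_3|)$ rows $z_2$. The number of primitive vectors of length at most $Y$ in this lattice is $O(1+Y^2/|z_3|)$, so $\sum_y|y|^{-1}\ll T_2$. The total is therefore
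\[\ll T_1^2T_2^2\sum_{0<|z_3|\ll T_3}|z_3|^{-1}\ll(T_1T_2T_3)^2\ll T^6.\qedhere\]
\end{proof}

\begin{proposition}\label{uniform}
For every class and every $X\ge1$,
\[\#\{f'\in\Gamma f:\|f'\|\le X\}\ll\begin{cases}M(f)X^3&\text{in case \textup{(B)},}\\ M(f)X^3(X^3/|d|)^{5/6}&\text{in case \textup{(C)}.}\end{cases}\]
\end{proposition}

\begin{proof}
Put $T=(X^3/|d|)^{1/6}$. For $g\in G(\R)$ write $g^{-1}x=Px+z$, with $z=0$ in case (B). Let $\|f'\|\le X$. Diagonalizing its quadratic part by a rotation, we can choose $g_{f'}$ with $\|P\|\ll T$. Let $\Psi$ be the indicator function of the set of $g$ with $\|P\|\le CT$ and $\|gf_t\|\le X$, where $C$ is a large absolute constant. Then $\int_H\Psi(g_{f'}h)\,dh\gg1$. By \eqref{unfold}, the number to be estimated is
\[\ll|d|M(f)\sup_y\sum_{\gamma\in\Gamma}\Psi(\gamma y).\]
By Lemma \ref{ball} there are $O(X^3/|d|)$ choices for the linear part of $\gamma$. This settles case (B).

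In case (C), fix the linear part. We then have a real polynomial $F$ of level $t$, whose quadratic part has matrix $A=O(X)$. We must count the $k\in\Z^3$ with $\|F(\cdot+k)\|\le X$. On the unit cube at such a $k$, both $F$ and $\nabla F$ are $O(X)$. The substitution $b=\nabla F(x)$ has Jacobian $2|d|$, and $\Delta=4dF(x)-b^t\adj(A)b$. So the number of $k$ is
\[\ll|d|^{-1}\Vol\{b:\ |b|\ll X,\ |b^t\adj(A)b+\Delta|\ll|d|X\}.\]
The matrix $\adj(A)$ has an eigenvalue of absolute value $\gg|d|^{2/3}$. Integrating first along its eigenvector, we obtain the bound
\[|d|^{-1}X^2\bigl(|d|^{1/3}X\bigr)^{1/2}=(X^3/|d|)^{5/6}.\qedhere\]
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}

Let $\phi$ be as above, with support in $\Delta>0$. The levels that meet the support of $\phi(\cdot/X)$ have $|d|\asymp X^3$ and $\Delta\asymp X^4$. By Proposition \ref{sums}, the failing classes of these levels have total mass $O(X^5/\sqrt{\log X})$. Those that are not generic have total mass $o(X^5/\sqrt{\log X})$. We apply Proposition \ref{equi} to the generic classes and Proposition \ref{uniform} to the others. This gives
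\[\sum_{f\text{ failure}}\phi(f/X)=X^3\sum_t\fM(t)J(t_X)+o\Bigl(\frac{X^8}{\sqrt{\log X}}\Bigr).\]
Place the weight $X^{-5}\sqrt{\log X}\,\fM(t)$ at the point $t_X=(y,z)$. By Proposition \ref{sums}, these measures converge vaguely on $z>0$ to $(8\pi)^{-1/2}\fS\,z^{-1/2}dy\,dz$. Since $df=d\omega_t\,dt$, we conclude that
\begin{equation}\label{smooth}
\sum_{f\text{ failure}}\phi(f/X)=\Bigl(\frac{\fS}{\sqrt{8\pi}}\int\frac{\phi(f)}{\sqrt{\Delta(f)}}\,df+o(1)\Bigr)\frac{X^8}{\sqrt{\log X}}.
\end{equation}

It remains to treat the failures near $d\Delta=0$. Fix $\eta>0$. We combine Proposition \ref{uniform} with the upper bound of Proposition \ref{sums} in dyadic ranges of $|d|$. For large $X$, the number of failures with $\|f\|\ll X$, and with $|d|\le\eta X^3$ or $\Delta\le\eta X^4$, is
\[\ll(\eta^{1/6}+\eta^{1/2})X^8/\sqrt{\log X}.\]
Together with \eqref{smooth}, this also shows that the integral in the theorem converges. We now approximate the indicator function of the rest of $\Omega_+$ from above and below by functions $\phi$, and let $\eta\to0$. \qed

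\subsection{Proof of Theorem \ref{thmB}}

By the proof of Proposition \ref{mass} and by Lemma \ref{dens}, the total mass of all classes of level $d$ is at most $2\prod_p\sigma_p(d)\ll_\epsilon|d|^\epsilon$. Also $M(aQ)=a^{-3}M(Q)$ for $a\ge1$. So the classes of level $d$ that are not generic have total mass $O(|d|^{-3/4+\epsilon})$. Summed over $|d|\ll X^3$, this is $o(X^{3/2})$.

Place the weight $X^{-3/2}\fM(d)$ at $y=d/X^3$. By Proposition \ref{sums}, these measures converge vaguely to $\frac12\fS_n|y|^{-1/2}dy$ on $ny<0$. By Propositions \ref{sums} and \ref{uniform}, there are $O(\eta^{1/2}X^{9/2})$ failures with $\|Q\|\ll X$ and $|d|\le\eta X^3$. The argument now concludes exactly as for Theorem \ref{thmC}. \qed

\appendix

\section{Background results}

We state here the standard results used above.

\begin{proposition}[\cite{OM}, \cite{Ser}, \cite{Weil}]\label{bg-arith}\
\begin{enumerate}[label=\upshape\arabic*.]
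\item Let $\Delta\in\Q^\times$. Let $s_v=\pm1$ be almost all equal to $1$, with product $1$, and with $s_v=1$ whenever $\Delta\in\Q_v^{\times2}$. Then some $a\in\Q^\times$ has $(\Delta,a)_v=s_v$ for all $v$.
\item Let $Q$ be a nonsingular indefinite rational ternary form. Then every element of $\Q^\times$ is a spinor norm from $\SO(Q)(\Q)$, and $\Spin(Q)(\Q)$ is dense in $\Spin(Q)(\A_{\rm fin})$. The Tamagawa number of $\SO(Q)$ is $2$.
\item The groups $\SL_3$ and $\SL_3\ltimes\mathbb G_a^3$ satisfy strong approximation and have Tamagawa number $1$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Dani--Margulis \cite{DM}, Mozes--Shah \cite{MS}]\label{bg-MS}
Let $G,\Gamma,H$ be as in Section \ref{s:proofs}, and let $\Gamma g_kH^\circ$ be periodic orbits. After passing to a subsequence, their invariant probability measures converge to the invariant probability measure on an orbit $\Gamma g\Lambda$ of a closed subgroup $\Lambda\supseteq H^\circ$. Moreover, for large $k$, a $\Gamma$-conjugate of $g_kH^\circ g_k^{-1}$ lies in $g\Lambda^\circ g^{-1}$.
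\end{proposition}

No mass escapes here, because $H^\circ$ lies in no proper parabolic subgroup of $\SL_3(\R)$ and the map $\Gamma\backslash G(\R)\to\SL_3(\Z)\backslash\SL_3(\R)$ is proper. The last assertion holds because, by \cite[Thm.~1.1]{MS}, the $k$th orbit lies in a small translate of the limiting orbit.

\begin{lemma}\label{bg-mult}
Let $\psi$ be a nonprincipal real character modulo $q$.
\begin{enumerate}[label=\upshape\arabic*.]
\item For $\sigma>1$ we have $\sum_p\psi(p)p^{-\sigma}\le\log\log3q+O(1)$.
\item The number of $w\le T$ with $\psi(p)=1$ for all $p\mid w$ is $O(T\sqrt{\log q/\log2T})$, uniformly for $T\ge1$. For fixed $\psi$ it is asymptotic to
\[\frac{T}{\sqrt{\pi\log T}}\prod_p\Bigl(1-\frac1p\Bigr)^{1/2}\Bigl(1-\frac{\mathbf 1_{\psi(p)=1}}p\Bigr)^{-1}.\]
\end{enumerate}
\end{lemma}

Part (1) is the bound $L(\sigma,\psi)\ll\log q$. The upper bound in (2) follows from (1) at $\sigma=1+1/\log2T$ and the Halberstam--Richert inequality. The asymptotic formula is given by the Landau--Selberg--Delange method. See \cite[Chs.~II.5 and III.3]{Ten}.

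\begin{lemma}[{\cite[Lemma~4]{HB}}]\label{bg-HB}
If $|x_m|,|y_l|\le1$, and $m,l$ run over the odd integers in $(M,2M]$ and $(N,2N]$, then
\[\sum_{m,l}x_my_l\leg lm\ll MN\min(M,N)^{-1/32}.\]
\end{lemma}

The analogue over a quadratic field is also well known; compare \cite[Sec.~21]{FI}. We include a proof of the version that we need.

\begin{lemma}\label{bg-bilinear}
Let $E$ be a real quadratic field, let $\kappa\in\{1,2\}$, and put $K(\nu,\fa)=(\nu/\fa)(\Nm\nu/\Nm\fa)^\kappa$. Let $\fa$ run over products of split prime ideals, with $\Nm\fa\le M$ odd and squarefree. Let $\nu$ run over integers of $E$ that generate distinct nonzero ideals and whose conjugates are $O(\sqrt N)$. If $|x_\fa|,|y_\nu|\le1$ and $k\ge1$ is an integer with $N^k\ge M^6$, then
\[\sum_{\fa,\nu}x_\fa y_\nu K(\nu,\fa)\ll_{E,k,\epsilon}M^{1-1/(2k)}N^{1+\epsilon}.\]
\end{lemma}

\begin{proof}
Call the sum $\Sigma$. Since $K$ is multiplicative in $\nu$, H\"older's inequality gives
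\[|\Sigma|^k\ll M^{k-1}\Bigl|\sum_\nu y'_\nu\sum_\fa x'_\fa K(\nu,\fa)\Bigr|.\]
Here $|x'_\fa|\le1$, the divisor bound gives $y'_\nu\ll N^\epsilon$, and $\nu$ now runs over a box of side $O(N^{k/2})$ in $\mathcal O_E\simeq\Z^2$.

For $\nu$ prime to $\Nm\fa$, the kernel is $(\nu/\bar\fa)$ if $\kappa=1$ and $(\nu/\fa)$ if $\kappa=2$. Otherwise it vanishes. So for $\fa\ne\fa'$ the product $K(\nu,\fa)K(\nu,\fa')$ is a nonprincipal character modulo $\Nm(\fa\fa')$, and its sum over the box is $O(M^2N^{k/2})$. By the Cauchy--Schwarz inequality in $\nu$,
\[|\Sigma|^k\ll M^{k-1}N^{k/2+\epsilon}\bigl(MN^k+M^4N^{k/2}\bigr)^{1/2}\ll M^{k-1/2}N^{k+\epsilon}.\qedhere\]
\end{proof}

\end{document}
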